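\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\d{\mathrm{d}}
\def\D{\mathrm{D}}
\def\cN{\mathcal{N}}
\def\tN{\widetilde{\mathcal{N}}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\eps{\varepsilon}

\begin{document}
\title{\Large\bf Counting and equidistribution of orbit points outside the finite measure case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a non-elementary discrete isometry group of a proper CAT$(-1)$ space, with non-arithmetic length spectrum, critical exponent $\delta$ and orbital function $N(R)$. When the Bowen--Margulis measure is finite, Roblin proved that $N(R)\sim ce^{\delta R}$ and that orbit points equidistribute. For infinite measure, such results have required a special structure of the group. We obtain them from growth conditions alone. Orbit points equidistribute as soon as $N(R)$ is of larger order than $e^{\delta R}/\sqrt R$. If the Poincar\'e series is regularly varying at $\delta$ with index $-\beta<-\frac12$, we also find the exact asymptotics of $N(R)$. An example shows that both thresholds are sharp.
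\end{abstract}

\section{Introduction and main results}

\subsection{Background}

Let $(X,d)$ be a proper CAT$(-1)$ space, for instance a real hyperbolic space or a locally finite metric tree, and let $\overline X=X\cup\partial X$. Let $G$ be a non-elementary discrete group of isometries of $X$. Fix $o\in X$ and write $|\gamma|:=d(o,\gamma o)$. The orbital function and the Poincar\'e series of $G$ are
\[
N(R):=\#\{\gamma\in G:|\gamma|\le R\},\qquad P(s):=\sum_{\gamma\in G}e^{-s|\gamma|}.
\]
We make two standing assumptions. The abscissa of convergence $\delta>0$ of $P$ is finite, and the length spectrum is non-arithmetic, which means that the translation lengths of the hyperbolic elements generate a dense subgroup of $\R$.

The orbital counting problem asks for the asymptotics of $N(R)$ and for the weak limit on $\overline X\times\overline X$ of
\[
\mathcal M_R:=\frac1{N(R)}\sum_{|\gamma|\le R}\D_{(\gamma o,\gamma^{-1}o)},
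\]
where $\D$ denotes a Dirac mass. The natural candidate is $\nu\otimes\nu$, with $\nu$ the Patterson--Sullivan probability measure seen from $o$ \cite{Patterson,Sullivan}. The problem splits according to the Bowen--Margulis measure $m$ of the geodesic flow:
\begin{itemize}
\item[(I)] $m$ is finite, which forces $P(\delta)=\infty$;
\item[(II)] $m$ is infinite and $P(\delta)=\infty$;
\item[(III)] $P(\delta)<\infty$.
\end{itemize}

\paragraph{Finite measure: case (I).} After the work of Margulis \cite{Margulis}, Lax and Phillips \cite{LP} and many others, this case was settled by Roblin \cite[Chapter 4]{Roblin}: $N(R)\sim ce^{\delta R}$ and $\mathcal M_R\to\nu\otimes\nu$. In the other two cases his theorem gives only $N(R)=o(e^{\delta R})$. See Link \cite{Link} for an extension to rank one Hadamard spaces.

\paragraph{Convergent groups: case (III).} Here there need not be a unique Patterson--Sullivan measure. We do not consider this case.

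\paragraph{Infinite measure: case (II).} The measure $\nu$ is again unique, but the counting theorems we know of concern particular families. Abelian covers were treated by Pollicott and Sharp \cite{PS}; see also \cite{AN} for the related mixing properties. The closest results to ours are those of Dal'bo, Peign\'e, Picaud and Sambusetti \cite{DPPS} and of Vidotto \cite{Vidotto}. They deal with geometrically finite groups of Schottky type whose dominant cusps have regularly varying tails, and obtain asymptotics of the form $N(R)\sim ce^{\delta R}R^{\beta-1}\ell(R)$ with $\ell$ slowly varying. Their proofs use a symbolic coding and transfer operators.

The model for these statements is the strong renewal theorem of Garsia and Lamperti \cite{GL} and Erickson \cite{Erickson}. It holds for every tail index $\beta>\frac12$. For $\beta\le\frac12$ it can be destroyed by a single long step \cite{Williamson,CD}. Its dynamical version, due to Melbourne and Terhesiu \cite{MT}, assumes a spectral gap for an induced map.

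We ask whether growth alone determines the answer in case (II), as the finiteness of $m$ does in case (I). We allow $G$ to be infinitely generated, and we assume no coding and no spectral gap.

\subsection{Main results}

Define the truncated Poincar\'e series
\[
U(R):=\sum_{|\gamma|\le R}e^{-\delta|\gamma|}.
\]
We begin with a criterion for equidistribution along a given sequence of radii.

\begin{thrm}\label{thm1}
Let $R_k\to\infty$ be such that $e^{-\delta R_k}N(R_k)U(R_k)\to\infty$. Then $P(\delta)=\infty$,
\[
\mathcal M_{R_k}\to\nu\otimes\nu,\qquad\mbox{and}\qquad \frac{N(R_k+t)}{N(R_k)}\to e^{\delta t}\quad\mbox{for all }t\in\R.
\]
\end{thrm}

Since $U(R)\ge\delta\int_0^Re^{-\delta t}N(t)\,\d t$, this has the following consequence.

\begin{cor}\label{cor}
If $\sqrt R\,e^{-\delta R}N(R)\to\infty$, then $\mathcal M_R\to\nu\otimes\nu$ and $N(R+t)/N(R)\to e^{\delta t}$ as $R\to\infty$.
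\end{cor}

The next theorem recovers $N$ from the behavior of $P$ on the real axis.

\begin{thrm}\label{thm2}
Assume that $\sigma\mapsto P(\delta+\sigma)$ is regularly varying at $0+$ with index $-\beta$, where $\beta\in(\frac12,1]$. Then, as $R\to\infty$,
\[
N(R)\sim\frac{P(\delta+1/R)}{\delta\,\Gamma(\beta)\,R}\,e^{\delta R}\qquad\mbox{and}\qquad\mathcal M_R\to\nu\otimes\nu.
\]
\end{thrm}

One example shows that neither threshold can be lowered.

\begin{thrm}\label{thm3}
Let $\ell$ be a positive, nondecreasing, slowly varying function tending to infinity. There is a group $G$ acting on a locally finite metric tree and satisfying the standing assumptions such that
\[
P(\delta+\sigma)\sim\frac{c}{\sqrt\sigma\,\ell(1/\sigma)}\qquad\mbox{and}\qquad\liminf_{R\to\infty}\ell(R)\sqrt R\,e^{-\delta R}N(R)>0,
\]
while along some sequence $R_k\to\infty$ the measures $\mathcal M_{R_k}$ converge to a Dirac mass, $N(R_k-t)/N(R_k)\to0$ for every $t>0$, and $R_ke^{-\delta R_k}N(R_k)/P(\delta+1/R_k)\to\infty$.
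\end{thrm}

\subsection{Proof strategies and discussions}

Both positive results rest on a smoothed count $\cN(\gamma)$ of the times at which the segment $[o,\gamma o]$ shadows a translate of the axis of a fixed hyperbolic element $g$.

For Theorem \ref{thm1}, we insert a copy of $g$ at one of these times, as Kesten \cite{Kesten} inserted patterns in his ratio limit theorem for self-avoiding walks. When $\cN(\gamma)$ is large, this shifts $|\gamma|$ by the translation length of $g$ and hardly changes the weighted count. The elements of length about $R$ with small $\cN(\gamma)$ are those whose geodesic makes one very long excursion, and their total weight is $O(1/U(R))$. The hypothesis says that this is negligible.

For Theorem \ref{thm2}, we give $\gamma$ the extra weight $e^{-\lambda\cN(\gamma)}$. Differentiating in $\lambda$ cuts the geodesic in two, so the resulting measure $Z_\lambda$ on lengths nearly solves $-\partial_\lambda Z_\lambda=Z_\lambda*Z_\lambda$. The same cutting gives the classical differential inequality for the susceptibility of self-avoiding walk \cite[Section 1.5]{MS}. This equation replaces the renewal equation. An $L^2$ estimate for it closes exactly when $\beta>\frac12$, and the rest follows the division into small, intermediate and large numbers of renewals used in \cite{GL}.

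We prove no counting asymptotics for $\beta\le\frac12$, a range which includes abelian covers. Theorem \ref{thm3} shows that further hypotheses are needed there. Its example is a tree, and we do not address whether the thresholds remain sharp among manifolds.

Section \ref{S2} studies $\cN$. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{S3}, except for Proposition \ref{key}, which is proved in Section \ref{S5}. Section \ref{S4} constructs the example.

Notation convention: $w(\gamma):=e^{-\delta|\gamma|}$, and $\mu(F):=\int F\,\d\mu$ for a measure $\mu$. Constants $c,C$ may depend on all the objects fixed before them, but never on $R$, $\lambda$ or the group elements being summed. For Karamata's theorems on regular variation we refer to \cite{BGT}.

\section{Elementary properties of the count $\cN$}\label{S2}

Let $(x|y)_p:=\frac12(d(p,x)+d(p,y)-d(x,y))$, $(x|y):=(x|y)_o$ and $\varrho(x,y):=e^{-(x|y)}$. We use four known facts.
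\begin{itemize}
\item[(F1)] The function $\varrho$ extends continuously to $\overline X\times\overline X$ and satisfies the triangle inequality \cite{NS}. The sets $\{x:\varrho(x,\xi)<r\}$ form a basis of neighborhoods of $\xi\in\partial X$. In particular $b(h,x):=d(o,hx)-d(o,x)=|h|-2(h^{-1}o|x)$ is continuous in $x\in\overline X$.
\item[(F2)] For $x,y,p\in X$, the distance from $p$ to $[x,y]$ is at most $(x|y)_p+1$.
\item[(F3)] $N(R)\le Ce^{\delta R}$, by the shadow lemma \cite{Sullivan,Roblin}. Hence $U(R+1)-U(R)\le C$.
\item[(F4)] If $P(\delta)=\infty$, then $\nu$ is the only probability measure on $\partial X$ with $\nu(f)=\int f(h\xi)e^{-\delta b(h,\xi)}\nu(\d\xi)$ for all $h\in G$ and all continuous $f$. Its support is the limit set \cite[Chapter 1]{Roblin}.
\end{itemize}
If a finite measure on $\partial X\times\partial X$ satisfies the relation in (F4) in each variable separately, it is a multiple of $\nu\otimes\nu$. To see this, integrate a nonnegative function of the second variable and apply (F4) to the first; then apply (F4) to the second marginal. When $P(\delta)=\infty$, the substitutions $\gamma\mapsto h\gamma$ and $\gamma\mapsto\gamma h^{-1}$ therefore give
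\begin{equation}\label{Patterson}
\frac1{P(s)}\sum_\gamma e^{-s|\gamma|}\D_{(\gamma o,\gamma^{-1}o)}\longrightarrow\nu\otimes\nu\qquad\mbox{as }s\downarrow\delta.
\end{equation}

Call $\Phi:\overline X\times\overline X\to[0,\infty)$ a \emph{window} if it is bounded, vanishes where $(x|y)>D$ for some $D$, and satisfies $|\Phi(x,y)-\Phi(x',y')|\le C(\varrho(x,x')+\varrho(y,y'))$. Put
\[
\Phi_\alpha(x,y):=\Phi(\alpha^{-1}x,\alpha^{-1}y),\qquad\cN_\Phi(\gamma):=\sum_{\alpha\in G}\Phi_\alpha(o,\gamma o).
\]
By (F2) and discreteness, for each $D$ we have, uniformly in $x,y\in X$ and $t\in\R$,
\begin{equation}\label{tube}
\#\{\alpha:(x|y)_{\alpha o}\le D,\ d(x,\alpha o)\in[t,t+1]\}\le C.
\end{equation}
In particular $\cN_\Phi(\gamma)\le C(1+|\gamma|)$.

\begin{lemma}\label{additive}
For every window $\Phi$ and every $D'$ there is $C$ such that $(\gamma_1^{-1}o|\gamma_2o)\le D'$ implies
\[
|\cN_\Phi(\gamma_1\gamma_2)-\cN_\Phi(\gamma_1)-\cN_\Phi(\gamma_2)|\le C.
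\]
\end{lemma}
\textbf{Proof: } Let $z=\gamma_1o$ and $y=\gamma_1\gamma_2o$, so that $(o|y)_z\le D'$. We must bound the sum over $\alpha$ of
\[
\Delta_\alpha:=|\Phi_\alpha(o,y)-\Phi_\alpha(o,z)-\Phi_\alpha(z,y)|.
\]
Write $p=\alpha o$ and $t=|\alpha|-|\gamma_1|$. If $\Delta_\alpha\ne0$, the triangle inequality gives $(o|y)_p\le D+D'$.

If $t\ge0$, then $(o|z)_p\ge t$, so $|\Phi_\alpha(o,y)-\Phi_\alpha(z,y)|$ and $\Phi_\alpha(o,z)$ are both at most $Ce^{-t}$. If $t<0$, then $(y|z)_p\ge|t|-D'$, so $|\Phi_\alpha(o,y)-\Phi_\alpha(o,z)|$ and $\Phi_\alpha(z,y)$ are both at most $Ce^{-|t|}$. Thus $\Delta_\alpha\le Ce^{-|t|}$, and we sum using \eqref{tube}. \hfill$\Box$

\medskip
Since $(h^{-1}o|\gamma o)\le|h|$, multiplying $\gamma$ on either side by a fixed $h$ changes $\cN_\Phi(\gamma)$ by a bounded amount.

Now fix a hyperbolic element $g\in G$ with translation length $a$, repelling point $\xi^-$ and attracting point $\xi^+$. Let $c_0:=2(\xi^-|\xi^+)$. For $r>0$ define
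\[
\cO^\pm:=\{x:\varrho(x,\xi^\pm)<r\},\qquad\phi^\pm(x):=\min\{1,(2-2\varrho(x,\xi^\pm)/r)_+\}.
\]
We have $d(x,gy)-d(x,y)=b(g,y)-2(x|gy)+2(x|y)$ and $b(g,\xi^+)=a$. So by (F1),
\[
\kappa(r):=\sup_{x\in\cO^-\cap X,\ y\in\cO^+\cap X}\big(|2(x|y)-c_0|+|d(x,gy)-d(x,y)-a|\big)
\]
tends to $0$ with $r$. We always take $r\le e^{-c_0-5}$ so small that $(x|y)$ and $(x|gy)$ are at most $c_0/2+1$ on $\cO^-\times\cO^+$. Set
\begin{gather*}
\chi(\gamma_1,\gamma_2):=\phi^-(\gamma_1^{-1}o)\phi^+(\gamma_2o),\\
\cN(\gamma):=\sum_{\gamma_1\gamma_2=\gamma}\chi(\gamma_1,\gamma_2),\qquad\tN(\gamma):=e^{\delta a}\sum_{\gamma_1g\gamma_2=\gamma}\chi(\gamma_1,\gamma_2).
\end{gather*}
These are the counts attached to the windows $\phi^-(x)\phi^+(y)$ and $e^{\delta a}\phi^-(x)\phi^+(g^{-1}y)$.

Suppose that $\chi(\gamma_1,\gamma_2)>0$, and let $\gamma=\gamma_1\gamma_2$ and $\gamma'=\gamma_1g\gamma_2$. Lemma \ref{additive} gives
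\begin{equation}\label{insert}
\big||\gamma'|-|\gamma|-a\big|\le\kappa(r),\qquad|\cN(\gamma')-\cN(\gamma)|+|\tN(\gamma')-\tN(\gamma)|\le C.
\end{equation}
The identity $(\gamma_1o|\gamma_1\gamma_2o)=|\gamma_1|-(\gamma_1^{-1}o|\gamma_2o)$ and its analogues give
\begin{equation}\label{ends}
\begin{split}
\varrho(\gamma o,\gamma_1o)+\varrho(\gamma'o,\gamma_1o)&\le Ce^{-|\gamma_1|},\\
\varrho(\gamma^{-1}o,\gamma_2^{-1}o)+\varrho(\gamma'^{-1}o,\gamma_2^{-1}o)&\le Ce^{-|\gamma_2|}.
\end{split}
\end{equation}

\begin{lemma}\label{tail}
For all large $R$ and all $J\ge1$,
\[
\sum_{|\gamma|\ge R,\ \cN(\gamma)\le J}w(\gamma)\le\frac{CJ^2}{U(2R)}.
\]
\end{lemma}
\textbf{Proof: } Let $\cS$ be the set of $\gamma$ with $\varrho(\gamma o,\xi^+)<r/4$, $\varrho(\gamma^{-1}o,\xi^-)<r/4$ and $|\gamma|\ge T_0$. We take $T_0$ so large that the bounds in \eqref{ends} are below $r/4$ for $\gamma_1,\gamma_2\in\cS$.

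Every point of $\overline X$ can be moved by $G$ into any given neighborhood of $\xi^+$, and likewise of $\xi^-$. By compactness there is a finite set $\mathcal F\subset G$ such that each long enough $\gamma$ has $h\gamma h'\in\cS$ for some $h,h'\in\mathcal F$. This operation changes $|\gamma|$ and $\cN(\gamma)$ by bounded amounts and is boundedly many to one. Hence, for $\delta<s\le\delta+1$ and large $R$,
\begin{equation}\label{core}
\sum_{\gamma\in\cS}e^{-s|\gamma|}\ge cP(s),\qquad\sum_{\gamma\in\cS,\,|\gamma|\le4R}w(\gamma)\ge cU(3R),
\end{equation}
and it suffices to prove the lemma for the sum over $\gamma\in\cS$, with $U(3R)$ in place of $U(2R)$.

Let $\omega=\gamma_1\gamma_2\gamma_3$ with $\gamma_i\in\cS$. Call $\alpha$ a \emph{full prefix} of $\omega$ if $\chi(\alpha,\alpha^{-1}\omega)=1$. By \eqref{ends}, $\gamma_1$ and $\gamma_1\gamma_2$ are full prefixes. We claim that
\begin{equation}\label{full}
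\#\{\mbox{full prefixes }\alpha:|\gamma_1|\le|\alpha|\le|\gamma_1\gamma_2|\}\le2\cN(\gamma_2)+C.
\end{equation}
For such $\alpha$ and $p=\alpha o$ we have $(o|\gamma_1o)_p\ge|\alpha|-|\gamma_1|$ and $(\gamma_1\gamma_2o|\omega o)_p\ge|\gamma_1\gamma_2|-|\alpha|-C$. Let $\Phi$ be the window of $\cN$. Since $\Phi_\alpha(o,\omega o)=1$, we get $\Phi_\alpha(\gamma_1o,\gamma_1\gamma_2o)\ge\frac12$ unless $|\alpha|$ is within a constant of $|\gamma_1|$ or $|\gamma_1\gamma_2|$. These values of $\Phi_\alpha$ sum to at most $\cN(\gamma_2)$, and \eqref{tube} bounds the number of exceptions. This proves \eqref{full}.

Fix $x\ge0$ and consider the triples in $\cS^3$ with $|\gamma_1|\in[x,x+R/2]$, $|\gamma_2|\ge R$ and $\cN(\gamma_2)\le J$. For large $R$ they all have $|\gamma_1\gamma_2|\ge x+R/2$. Among the triples with a given product $\omega$, apply \eqref{full} to one with the shortest $\gamma_1$ and to one with the longest $\gamma_1\gamma_2$. This shows that each of $\gamma_1$ and $\gamma_1\gamma_2$ takes at most $2J+C$ values. As $|\omega|\le\sum_i|\gamma_i|$, the sum of $\prod_ie^{-s|\gamma_i|}$ over all our triples is at most $(2J+C)^2P(s)$.

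Sum over $\gamma_3$ using \eqref{core} and let $s\downarrow\delta$. Then add the inequalities for $x=0,R/2,\dots,7R/2$ and use the second part of \eqref{core}. \hfill$\Box$

\medskip
The next lemma says that the opportunities to insert $g$ and to delete $g$ balance each other.

\begin{lemma}\label{balance}
Let $\eta\in(0,1)$, $\Theta>0$, $J\ge1$ and $(1+\delta)\kappa(r)\le\eta$. Let $\mathcal B$ be the set of $\gamma$ for which $\cN\le J$, or $\cN\ge e^{3\eta}\tN$, or $\tN\ge e^{3\eta}\cN$. Then for large $R$,
\[
\sum_{\gamma\in\mathcal B}w(\gamma)e^{-\Theta||\gamma|-R|}\le\frac C{U(R)}.
\]
\end{lemma}
\textbf{Proof: } For $0<\theta\le\Theta$ write $w_R(\gamma):=w(\gamma)e^{-\theta||\gamma|-R|}$. Lemma \ref{tail} at radius $R/2$ and (F3) show that, for each $c>0$,
\begin{equation}\label{few}
\sum_\gamma w_R(\gamma)e^{-c\cN(\gamma)}\le\frac C{U(R)}+CRe^{-\theta R/2}\le\frac C{U(R)}.
\end{equation}
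This handles the set $\{\cN\le J\}$.

Let $f:=w_R\exp(-\theta(e^{3\eta}\tN-\cN)_+)$. By \eqref{insert} we may fix $\theta$ so small that the ratio of $f(\gamma_1\gamma_2)$ to $e^{\delta a}f(\gamma_1g\gamma_2)$ lies in $[e^{-2\eta},e^{2\eta}]$ whenever $\chi(\gamma_1,\gamma_2)>0$. Multiplying by $\chi$ and summing over pairs gives
\[
\sum_\gamma(\cN-e^{2\eta}\tN)f\le0,
\]
where the sum converges absolutely by (F3). On $\{\cN\ge e^{3\eta}\tN\}$ the summand is at least $(1-e^{-\eta})\cN w_R$. Where the summand is negative we have $e^{3\eta}\tN-\cN\ge\eta\max(\cN,\tN)$, so its absolute value is at most $Cw_Re^{-\theta\eta\cN/2}$. By \eqref{few},
\[
\sum_{\cN\ge e^{3\eta}\tN}\cN w_R\le\frac C{U(R)}.
\]
The same argument applies with $\cN$ and $\tN$ exchanged. Outside $\{\cN\le J\}$ the larger of the two counts exceeds $1$, and the lemma follows. \hfill$\Box$

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{S3}

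Fix $\Theta\in(0,\delta)$. On the compact space $\mathcal K:=\overline X\times\overline X\times[-\infty,\infty]$ define
\[
\Pi_R:=\sum_\gamma h_R(\gamma)\,\D_{(\gamma o,\gamma^{-1}o,|\gamma|-R)},\qquad h_R(\gamma):=w(\gamma)e^{-\Theta||\gamma|-R|},
\]
and let $u(R)$ be its total mass. Note that $e^{-\delta R}N(R)\le u(R)\le C$.

\begin{lemma}\label{shift}
Let $a$ be the translation length of a hyperbolic element of $G$, let $\Psi\in C(\mathcal K)$ and let $\eps>0$. Then for large $R$,
\[
|\Pi_{R+a}(\Psi)-\Pi_R(\Psi)|\le\eps u(R)+\frac C{U(R)}.
\]
\end{lemma}
\textbf{Proof: } We may assume $|\Psi|\le1$. Take $g$ with translation length $a$. We choose successively $\eta$ small, $r$ as in Lemma \ref{balance}, $T$ large and $J$ large. Write $\Psi_R(\gamma):=\Psi(\gamma o,\gamma^{-1}o,|\gamma|-R)$ and $S:=1+\cN+\tN$, and consider
\begin{align*}
I&:=\sum_{\gamma_1,\gamma_2}\chi(\gamma_1,\gamma_2)\frac{h_R\Psi_R}S(\gamma_1\gamma_2)=\sum_\gamma\frac\cN S\,h_R\Psi_R,\\
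\widetilde I&:=e^{\delta a}\sum_{\gamma_1,\gamma_2}\chi(\gamma_1,\gamma_2)\frac{h_{R+a}\Psi_{R+a}}S(\gamma_1g\gamma_2)=\sum_\gamma\frac\tN S\,h_{R+a}\Psi_{R+a}.
\end{align*}
Outside $\mathcal B$, both $\cN/S$ and $\tN/S$ are within $\eta+1/J$ of $\frac12$. Also $h_{R+a}\le e^{\Theta a}h_R$. By Lemma \ref{balance},
\[
|I-\tfrac12\Pi_R(\Psi)|+|\widetilde I-\tfrac12\Pi_{R+a}(\Psi)|\le2e^{\Theta a}(\eta+1/J)u(R)+C/U(R).
\]

It remains to compare the two sums over pairs term by term. Let $\gamma=\gamma_1\gamma_2$ and $q:=\chi(\gamma_1,\gamma_2)h_R(\gamma)/S(\gamma)$. The sum of $q$ over the pairs with product $\gamma$ is at most $h_R(\gamma)$. By \eqref{insert}, both terms attached to a pair are at most $Cq$ in absolute value, with $C$ independent of $T$ and $J$. There are three kinds of pairs.
\begin{itemize}
\item The pairs with $\cN(\gamma)\le J$ contribute $O(1/U(R))$, by Lemma \ref{balance}.
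\item For each $\gamma$, at most $2N(T)$ pairs have $\min(|\gamma_1|,|\gamma_2|)\le T$. Those with $\cN(\gamma)>J$ contribute at most $CN(T)u(R)/J$ in total.
\item For every other pair, \eqref{insert}, \eqref{ends} and the uniform continuity of $\Psi$ show that the two terms differ by at most $\eps q/10$, provided that $\eta$ is small and $T,J$ are large.
\end{itemize}
Taking $J$ large compared with $N(T)$ finishes the proof. \hfill$\Box$

\begin{prop}\label{limit}
If $R_k\to\infty$ and $u(R_k)U(R_k)\to\infty$, then $P(\delta)=\infty$ and
\[
\frac{\Pi_{R_k}}{u(R_k)}\longrightarrow\nu\otimes\nu\otimes\frac\Theta2e^{-\Theta|t|}\d t.
\]
\end{prop}
\textbf{Proof: } Since $u$ is bounded, $U(R_k)\to\infty$, so $P(\delta)=\infty$. Let $\pi$ be a limit point of the probability measures $\Pi_{R_k}/u(R_k)$. We have $\Pi_{R+a}(\Psi)=\Pi_R(\Psi_a)$, where
\[
\Psi_a(x,y,t):=e^{\Theta(|t|-|t-a|)}\Psi(x,y,t-a)
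\]
is again continuous on $\mathcal K$. By Lemma \ref{shift}, $\pi(\Psi_a)=\pi(\Psi)$ for every translation length $a$. This identity extends to bounded Borel functions. At $t=\pm\infty$ the multiplier is $e^{\pm\Theta a}\ne1$, so $\pi$ gives no mass to $\{t=\pm\infty\}$. Consequently $\pi$ is carried by $\partial X\times\partial X\times\R$.

The Radon measure $e^{\Theta|t|}\pi$ is invariant under the shift of $t$ by any translation length. Its periods form a closed subgroup of $\R$, so by non-arithmeticity it equals $\pi_0\otimes\d t$ for some finite measure $\pi_0$.

For $h\in G$ we have $|h\gamma|=|\gamma|+b(h,\gamma o)$, and $\varrho((h\gamma)^{-1}o,\gamma^{-1}o)\to0$ as $|\gamma|\to\infty$. Substitute $\gamma\mapsto h\gamma$ in the integral of a test function with compact support in $t$, and pass to the limit. We find
\[
\pi_0(f)=\int f(h\xi,\xi')e^{-\delta b(h,\xi)}\pi_0(\d\xi,\d\xi')
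\]
for all continuous $f$. The same holds in the second variable, by the symmetry $\gamma\mapsto\gamma^{-1}$. Thus $\pi_0$ is a multiple of $\nu\otimes\nu$, and the multiple is $\Theta/2$ because $\pi$ has mass one. \hfill$\Box$

\medskip
\noindent\textbf{Proof of Theorem \ref{thm1}: } Proposition \ref{limit} applies because $u(R)\ge e^{-\delta R}N(R)$. For $f\in C(\overline X\times\overline X)$ and $s\in\R$, the function $f(x,y)e^{\delta t+\Theta|t|}1_{\{t\le s\}}$ is bounded on $\mathcal K$, and continuous almost everywhere for the limit measure. Integrating it gives
\begin{equation}\label{count}
\frac{e^{-\delta R_k}}{u(R_k)}\sum_{|\gamma|\le R_k+s}f(\gamma o,\gamma^{-1}o)\longrightarrow\frac\Theta{2\delta}\,e^{\delta s}\,(\nu\otimes\nu)(f).
\end{equation}
Dividing by the case $f=1$, $s=0$ yields both assertions. \hfill$\Box$

\medskip
For Theorem \ref{thm2} we fix $g$ and restrict the count to a sector. Put
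\[
t(\gamma):=|\gamma|-c_0,\qquad\phi(\gamma):=\phi^+(\gamma o)\phi^-(\gamma^{-1}o),
\]
and, for $\lambda\ge0$,
\[
Z_\lambda:=\sum_\gamma\phi(\gamma)e^{-\delta t(\gamma)-\lambda\cN(\gamma)}\,\D_{t(\gamma)}.
\]
Let $e_\sigma(t):=e^{-\sigma t}$ and $Q(\sigma):=Z_0(e_\sigma)$. If $P(\delta)=\infty$, then \eqref{Patterson} gives
\begin{equation}\label{Q}
Q(\sigma)\sim c_\phi P(\delta+\sigma)\quad\mbox{as }\sigma\downarrow0,\qquad c_\phi:=e^{\delta c_0}\nu(\phi^+)\nu(\phi^-)>0.
\end{equation}
The main estimate is the following; we prove it in Section \ref{S5}.

\begin{prop}\label{key}
Under the assumption of Theorem \ref{thm2}, for every $\eps'>0$ one can choose $r$ and $\Theta\in(0,\delta)$ so that $v(R):=\int e^{-\Theta|t-R|}Z_0(\d t)$ satisfies
\[
\limsup_{R\to\infty}\Big|\frac{\Theta R\,v(R)}{2Q(1/R)}-\frac1{\Gamma(\beta)}\Big|\le\eps'.
\]
\end{prop}

\noindent\textbf{Proof of Theorem \ref{thm2}: } Take $\eps'<1/\Gamma(\beta)$, and $r,\Theta$ as in Proposition \ref{key}. Karamata's Tauberian theorem gives $U(R)\sim P(\delta+1/R)/\Gamma(1+\beta)$. As $v(R)\le Cu(R)$ and $\beta>\frac12$,
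\[
u(R)U(R)\ge cU(R)^2/R\to\infty.
\]
So Proposition \ref{limit} and \eqref{count} hold along every sequence $R_k\to\infty$. In particular $\mathcal M_R\to\nu\otimes\nu$ and $e^{-\delta R}N(R)\sim\Theta u(R)/(2\delta)$.

Applying Proposition \ref{limit} to $\phi^+(x)\phi^-(y)e^{\Theta(|t|-|t-c_0|)}$ gives $v(R)\sim c_\phi u(R)$. Together with \eqref{Q},
\[
\frac{\delta Re^{-\delta R}N(R)}{P(\delta+1/R)}\sim\frac{\Theta R\,v(R)}{2Q(1/R)}.
\]
The left-hand side does not depend on $\eps'$. Letting $\eps'\downarrow0$ proves the theorem. \hfill$\Box$

\section{Proof of Theorem \ref{thm3}}\label{S4}

We use a tree analogue of the Schottky groups with a convergent cusp in \cite{DOP,DPPS}. As in the counterexamples to the strong renewal theorem \cite{Williamson}, we then pile up mass at sparse lengths.

\paragraph{A family of groups.} Let $(p_j)_{j\ge1}$ be a positive probability vector with $p_{j+1}\le2p_j$. Then $t_j:=j-1-\log_2p_j$ is positive, nondecreasing and tends to infinity. Put $b_0:=t_1/2$.

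Let $H:=\bigoplus_{j\ge1}\Z/2\Z$, and let $H_j$ be the sum of the first $j$ factors. Give the elements of $H_j\setminus H_{j-1}$ the length $|h|:=t_j-b_0$. In $H\times[0,\infty)$, identify $(h,x)$ with $(h',x)$ when $|h^{-1}h'|\le2x$. The result is a locally finite tree with set of leaves $H$ and a single end $\xi_\infty$, in which $d(h,h')=|h^{-1}h'|$.

Let $G:=H*\langle\iota\rangle$ with $\iota^2=1$. Attach a copy of this tree to each coset $\gamma H$, and join $\gamma$ to $\gamma\iota$ by an edge of length $b_0$. This gives a proper, locally finite tree $X$, on which $G$ is discrete and non-elementary. With $o$ the identity, $|\gamma|$ is the sum of the lengths of the syllables of $\gamma$.

Each element is uniquely an optional $\iota$, followed by blocks $h\iota$, followed by an optional $h$, where all the letters $h$ are nontrivial. Hence
\[
P(s)=\frac{(1+e^{-sb_0})(1+e^{sb_0}f(s))}{1-f(s)},\qquad f(s):=\sum_j2^{j-1}e^{-st_j}.
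\]
Since $2^{j-1}2^{-t_j}=p_j$, we have $\delta=\log2$, and $f(\delta+\sigma)$ is the Laplace transform of the probability measure $F:=\sum_jp_j\D_{t_j}$.

\paragraph{Choice of the weights.} Start with $p_j$ proportional to $\ell(j')(j')^{-3/2}$, where $j'=\max(j,j_0)$ and $j_0$ is large. Then $F(t,\infty)\sim c\,\ell(t)t^{-1/2}$, and Karamata's theorems give
\begin{equation}\label{example}
P(\delta+\sigma)\sim\frac{c'}{\sqrt\sigma\,\ell(1/\sigma)},\qquad U(R)\sim\frac{c''\sqrt R}{\ell(R)}.
\end{equation}
We modify $(p_j)$ in stages. Each stage changes finitely many terms and keeps $p_1$, so it preserves \eqref{example} with the same constants.

At stage $k$, let $N'$ be the current orbital function. We have $\delta\int_0^Re^{-\delta t}N'(t)\,\d t\le U(R)$ and $t_{j+1}-t_j\to1$. So there are arbitrarily large $j$ such that
\[
e^{-\delta(t_j-b_0)}N'(t_j-b_0)\le\frac C{\sqrt j\,\ell(j)},
\]
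with $C$ independent of $k$. Choose such a $j=j_k\ge10j_{k-1}$, very large, and put $R_k:=t_j-b_0$. Let $i_k$ be the largest integer with $2^{i_k}p_j\le j^{-1/2}$. Replace $p_{j+i}$ by $2^ip_j$ for $1\le i\le i_k$, which makes $t_{j+i}=t_j$. This adds a mass of at most $2j^{-1/2}$. Remove the same mass by multiplying the $p_n$ with $j+i_k<n\le2j$ by a common factor, which is $1-O(1/\ell(j))$.

The inequalities $p_{n+1}\le2p_n$ survive. The tail sums of $(p_n)$ change only for $n\in[j,2j]$, and there only by $O(j^{-1/2})$.

\paragraph{Verification.} The final vector still satisfies $t_j\sim j$ and $F(t,\infty)\sim c\,\ell(t)t^{-1/2}$, so \eqref{example} holds. The $t_j$ are translation lengths, namely those of the elements $h\iota$. Along the unmodified indices, $t_{j+1}-t_j$ tends to $1$ and differs from $1$ infinitely often. Hence both $F$ and the length spectrum are non-arithmetic.

Erickson \cite[Theorem 1]{Erickson} proved that, for a non-arithmetic law $F$ on $(0,\infty)$ whose tail is regularly varying with index in $[-\frac12,0)$,
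\[
\liminf_{R\to\infty}\Big(\int_0^RF(t,\infty)\,\d t\Big)\sum_{n\ge0}F^{*n}(R-1,R]>0.
\]
Counting only the products of blocks $h\iota$ gives the stated lower bound on $N(R)$.

An element of length at most $R_k$ either has all its $H$-syllables in $H_{j_k}$, or belongs to $H_{j_k+i_k}\setminus H_{j_k}$. There are at most $Ce^{\delta R_k}/(\sqrt{j_k}\,\ell(j_k))$ elements of the first kind. Those of the second kind have length exactly $R_k$, and their number is at least
\[
2^{j_k+i_k-1}=e^{\delta(R_k+b_0)}2^{i_k}p_{j_k}\ge\tfrac12e^{\delta R_k}j_k^{-1/2}.
\]
They therefore make up a proportion $1-o(1)$ of the ball. They are involutions and their orbit points tend to $\xi_\infty$, so $\mathcal M_{R_k}\to\D_{(\xi_\infty,\xi_\infty)}$. The other two assertions follow from the same count and \eqref{example}. \hfill$\Box$

\section{Proof of Proposition \ref{key}}\label{S5}

Set $\eta:=(2-1/\beta)/10\in(0,\frac1{10}]$, and let $\eps>0$ be small in terms of $\beta$. Choose $r$ with $4(1+\delta)\kappa(r)\le\eps$. In this section the constants implied by $\lesssim$ \emph{depend only on $\beta$}. The thresholds for small $\lambda$ and large $R$ may depend on everything fixed before them, and we decrease the threshold $\lambda_0$ finitely many times.

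By \eqref{Q}, $Q$ is regularly varying with index $-\beta$. For small $\lambda$ define $\sigma_\lambda$ by $Q(\sigma_\lambda)=1/\lambda$. It is increasing in $\lambda$ and regularly varying at $0$ with index $1/\beta=2-10\eta$.

Since $\varrho(x,\xi^\pm)\ge e^{-d(o,x)}$ and $r\le e^{-c_0-5}$, the measures $Z_\lambda$ live on $[5,\infty)$. Call a bounded function $F:[4,\infty)\to(0,\infty)$ \emph{admissible} if $\log F$ is $\frac12$-Lipschitz. Let $Y_\lambda:=-\partial_\lambda Z_\lambda$, the measure obtained by giving each $\gamma$ the extra factor $\cN(\gamma)$.

\paragraph{Step 1: the Riccati equation.} We claim that there are $\lambda_0>0$ and $C_0$ such that, for $0\le\lambda\le\lambda_0$ and admissible $F$,
\begin{equation}\label{Riccati}
|Y_\lambda(F)-Z_\lambda*Z_\lambda(F)|\le\eps\,Z_\lambda*Z_\lambda(F)+C_0Z_\lambda(F),
\end{equation}
whenever the right-hand side is finite.

Write $W:=e^{-\delta t-\lambda\cN}$. By the definition of $\cN$,
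\[
Y_\lambda(F)=\sum_{\gamma_1,\gamma_2}\chi(\gamma_1,\gamma_2)\,\phi(\gamma_1\gamma_2)\,W(\gamma_1\gamma_2)\,F(t(\gamma_1\gamma_2)).
\]
If $\chi(\gamma_1,\gamma_2)>0$, then $|t(\gamma_1\gamma_2)-t(\gamma_1)-t(\gamma_2)|\le\kappa(r)$. By Lemma \ref{additive}, for small $\lambda_0$ we may replace the last two factors by $W(\gamma_1)W(\gamma_2)F(t(\gamma_1)+t(\gamma_2))$, at the cost of a factor in $[e^{-\eps/2},e^{\eps/2}]$. By \eqref{ends},
\[
\chi(\gamma_1,\gamma_2)\phi(\gamma_1\gamma_2)=\big(\phi(\gamma_1)+O(e^{-|\gamma_1|})\big)\big(\phi(\gamma_2)+O(e^{-|\gamma_2|})\big).
\]
The main term gives $Z_\lambda*Z_\lambda(F)$. As $F(t+t')\le e^{t/2}F(t')$ and $P(\delta+\frac12)<\infty$, the other terms contribute at most $CZ_\lambda(F)+CF(4)$. Finally $F(4)\le CZ_\lambda(F)$, because $\phi(g^n)=1$ for some $n$. This proves \eqref{Riccati}.

Take $F=e_\sigma$ with $0<\sigma\le\frac12$. Then $y(\lambda):=1/Z_\lambda(e_\sigma)$ satisfies $|y'-1|\le\eps+C_0y$ and $y(0)=1/Q(\sigma)$. Arrange that $4C_0\lambda_0\le\eps$. If $1/Q(\sigma)\le\lambda_0$, then $y\le3\lambda_0$ on $[0,\lambda_0]$, and so
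\begin{equation}\label{mass}
\Big|\frac1{Z_\lambda(e_\sigma)}-\frac1{Q(\sigma)}-\lambda\Big|\le2\eps\lambda.
\end{equation}
Letting $\sigma\downarrow0$ shows that $\rho_\lambda:=\lambda Z_\lambda$ has mass in $[1-2\eps,1+3\eps]$ for $0<\lambda\le\lambda_0$. In particular $\rho_\lambda$ is smooth in $\lambda$ in total variation.

Put $\lambda=e^{-\tau}$ and let a dot denote $\partial_\tau$. Then \eqref{Riccati} gives
\begin{equation}\label{flow}
\dot\rho=-\rho+\rho*\rho+\mathsf e,\qquad|\mathsf e(F)|\le\eps\,(\rho*\rho+\rho)(F)\quad\mbox{for admissible }F,
\end{equation}
where $\mathsf e:=\lambda^2Y_\lambda-\rho*\rho$.

\paragraph{Step 2: the Fourier transform.} Write $\widehat\rho(\theta):=\int e^{i\theta t}\rho(\d t)$. We claim that there are $A\lesssim1$ and $\theta_1>0$ such that, after decreasing $\lambda_0$,
\begin{equation}\label{active}
|\widehat\rho_\lambda(\theta)|\le\eta\qquad\mbox{for }\lambda\le\lambda_0\mbox{ and }A\sigma_\lambda\le|\theta|\le\theta_1.
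\end{equation}

Fix a small $\theta>0$ and let $p:=\widehat\rho(\theta)$. Testing \eqref{flow} against $1$ and against the functions $3+\cos(\theta t+c)$ gives
\begin{equation}\label{logistic}
|\dot p+p-p^2|\le15\eps.
\end{equation}

Start at $\lambda=1/Q(\theta)$. There $\rho(e_\theta)\ge0.49$ by \eqref{mass}. The range $\theta t>3$ contributes at most $0.06$ to this integral. The range $\theta t<10^{-3}$ contributes at most $eQ(10^3\theta)/Q(\theta)\le0.1$, if $\theta\le\theta_1$ and $\theta_1$ is small. Hence $\rho$ gives mass at least $\frac14$ to $\{10^{-3}\le\theta t\le3\}$. For small $\eps$ it follows that $|1-p|\ge c_1$, with $c_1>0$ an absolute constant.

As long as $|p|\ge\eta$, the function $q:=1/p-1$ satisfies $|\dot q-q|\le15\eps/\eta^2$ by \eqref{logistic}. It starts with $|q|\ge c_1/2$. So for small $\eps$, $|q|$ grows at least like $e^{\tau/2}$, and $|p|\le\eta$ is reached within a time $\tau_*\lesssim1$. The disc $\{|p|\le\eta\}$ is forward invariant by \eqref{logistic}. Thus $|\widehat\rho_\lambda(\theta)|\le\eta$ whenever $\sigma_{\lambda e^{\tau_*}}\le\theta\le\theta_1$, and regular variation gives \eqref{active}.

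\paragraph{Step 3: energy estimates.} Fix $\Theta:=\min(\eps\theta_1,\delta/2,1/8)$ and let $k_x(t):=e^{-\Theta|t-x|}$. Let $\mathsf c$ be the Cauchy law with density $\Theta/(\pi(\Theta^2+\theta^2))$. For finite signed measures put
\[
\langle\mu,\mu'\rangle:=\iint e^{-\Theta|t-t'|}\mu(\d t)\mu'(\d t')=\int\widehat\mu\,\overline{\widehat{\mu'}}\,\d\mathsf c,\qquad\|\mu\|^2:=\langle\mu,\mu\rangle.
\]
Then $\mathsf c[-x,x]\le x/\Theta$ and $|\mu*\mu'(k_x)|\le\|\mu\|\,\|\mu'\|$. For positive $\mu\neq0$, the function $x\mapsto\mu(k_x)$ is admissible, and
\begin{equation}\label{high}
\int_{|\theta|>\theta_1}|\widehat\mu|^2\,\d\mathsf c\le2\eps\iint e^{-\theta_1|t-t'|}\mu(\d t)\mu(\d t')\le2\eps\|\mu\|^2.
\end{equation}
Indeed, on $\{|\theta|>\theta_1\}$ the density of $\mathsf c$ is at most $2\eps$ times that of the Cauchy law of scale $\theta_1$.

By \eqref{flow}, every positive $\mu$ satisfies
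\begin{equation}\label{pair}
|\langle\mathsf e,\mu\rangle|\le3\eps\|\rho\|\,\|\mu\|.
\end{equation}
Split the frequencies into $|\theta|<A\sigma_\lambda$, the range in \eqref{active}, and $|\theta|>\theta_1$. This gives
\[
\langle\rho*\rho,\rho\rangle\le\int|\widehat\rho|^3\,\d\mathsf c\le2A\sigma_\lambda/\Theta+(\eta+3\eps)\|\rho\|^2.
\]
Therefore
\[
\partial_\tau\|\rho\|^2\le-(2-4\eta)\|\rho\|^2+4A\sigma_\lambda/\Theta.
\]
Since $2-4\eta>1/\beta$, integrating and using Karamata's theorem yields, for small $\lambda$,
\begin{equation}\label{energy}
\|\rho_\lambda\|^2\lesssim\sigma_\lambda/\Theta.
\end{equation}

We next show that this energy sits at frequencies of order $\sigma_\lambda$. Taking $\mu=\lambda^2Y_\lambda$ in \eqref{pair} gives $\|\lambda^2Y_\lambda\|\le2\|\rho\|$. Using \eqref{pair} for both $\lambda^2Y_\lambda$ and $\rho*\rho$ then gives $\|\mathsf e\|^2\lesssim\eps\|\rho\|^2$.

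Fix $s$ with $e^{-4\eta s}=\sqrt\eps$. On $\mathcal H:=\{A\sigma_{\lambda e^s}\le|\theta|\le\theta_1\}$, \eqref{flow} and \eqref{active} give
\[
|\widehat\rho_\lambda|\le e^{-(1-\eta)s}|\widehat\rho_{\lambda e^s}|+\int_0^se^{-(1-\eta)x}|\widehat{\mathsf e}_{\lambda e^x}|\,\d x.
\]
Take norms in $L^2(\mathcal H,\mathsf c)$. For small $\lambda$ we have $\sigma_{\lambda e^x}\le2e^{x/\beta}\sigma_\lambda$ on $[0,s]$, and $1-\eta-1/(2\beta)=4\eta$. With \eqref{energy} and \eqref{high}, we obtain $K=K(\eps,\beta)$ such that, for small $\lambda$,
\begin{equation}\label{smooth}
\int_{|\theta|\ge K\sigma_\lambda}|\widehat\rho_\lambda|^2\,\d\mathsf c\lesssim\eps\,\sigma_\lambda/\Theta.
\end{equation}

\paragraph{Step 4: the part of $\rho$ far from the origin.} For large $R$ put $Q_R:=Q(1/R)$, $\psi:=1-e_{1/R}$, $\mu_\lambda:=\psi\rho_\lambda$ and $T_\lambda:=\mu_\lambda(1)$. The function $\psi$ is admissible, and so is its product with $x\mapsto\mu_\lambda(k_x)$. Moreover
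\[
\psi\cdot(\rho*\rho)=\mu*(2\rho-\mu)\le2\mu*\rho.
\]
Let $L_0:=4/\eta$, and consider $L_0/Q_R\le\lambda\le\lambda_0$. By \eqref{mass}, $T_\lambda\le5\eps+1/(\lambda Q_R)\le\eta/2$. Then \eqref{flow} gives $\dot T\ge(1-8\eps-T)T\ge(1-\eta)T$. Integrating up to $\lambda=L_0/Q_R$, we get
\begin{equation}\label{far-mass}
T_\lambda\le T^*_\lambda:=\big(L_0/(\lambda Q_R)\big)^{1-\eta}.
\end{equation}

In the range of \eqref{active} we have $|2\widehat\rho-\widehat\mu|\le3\eta$. Everywhere, $|2\widehat\rho-\widehat\mu|\le3$ and $|\widehat\mu|\le T$. The splitting of frequencies from Step 3 gives
\[
\tfrac12\partial_\tau\|\mu\|^2\le-(1-3\eta-10\eps)\|\mu\|^2+3T^2A\sigma_\lambda/\Theta\lesssim(T_\lambda^*)^2\sigma_\lambda/\Theta.
\]
The function $\lambda^{-2(1-\eta)}\sigma_\lambda$ is regularly varying with negative index $-8\eta$, and $\|\mu_{\lambda_0}\|\le T^*_{\lambda_0}$. So there is $\lambda_1\le\lambda_0$, independent of $R$, such that
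\begin{equation}\label{far-energy}
\|\mu_\lambda\|^2\lesssim(T_\lambda^*)^2\sigma_\lambda/\Theta\qquad\mbox{for }L_0/Q_R\le\lambda\le\lambda_1.
\end{equation}
We take $\lambda_1$ so small that \eqref{energy} and \eqref{smooth} also hold for $\lambda\le\lambda_1$.

\paragraph{Step 5: conclusion.} Let $x\in[R,2R]$ and $M_R:=Q_R/(\Theta R)$. We have
\[
v(x)=Z_0(k_x)=Z_{\lambda_1}(k_x)+\int_0^{\lambda_1}Y_\lambda(k_x)\,\d\lambda.
\]
Note that $k_x\le3\psi k_x+e^{-\Theta R/2}$. By \eqref{far-mass}, $Z_{\lambda_1}(k_x)=O(Q_R^{\eta-1})$, which is $o(M_R)$ because $\beta(2-\eta)>1$. Hence \eqref{Riccati} gives
\begin{equation}\label{vI}
|v(x)-I(x)|\le\eps(I(x)+v(x))+o(M_R),\qquad I(x):=\int_0^{\lambda_1}Z_\lambda*Z_\lambda(k_x)\,\d\lambda.
\end{equation}
Fix $L\ge L_0$ and cut the integral defining $I$ at $1/(LQ_R)$ and at $L/Q_R$.

\emph{Large $\lambda$.} For $\lambda\ge L/Q_R$, \eqref{energy} and \eqref{far-energy} give
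\[
Z_\lambda*Z_\lambda(k_x)\le\lambda^{-2}\big(6\|\mu_\lambda\|\,\|\rho_\lambda\|+2e^{-\Theta R/2}\big)\lesssim\lambda^{-2}\big(T^*_\lambda\sigma_\lambda/\Theta+e^{-\Theta R/2}\big).
\]
By Karamata's theorem and $\sigma_{L/Q_R}\sim L^{1/\beta}/R$, this range contributes $\lesssim L^{-9\eta}M_R$.

\emph{Small $\lambda$.} Let $Z':=e_{1/R}Z_0$, which has mass $Q_R$, and let $\lambda':=1/(4Q_R)$. Apply \eqref{Riccati} for $\lambda\in[0,\lambda']$ to the function $t\mapsto e^{-t/R}Z'(k_t)$, and use $Z_\lambda\le Z_0$. This gives
\[
\|Z'\|^2\le\|Z_{\lambda'}\|\,\|Z'\|+\lambda'\big((1+\eps)Q_R+C_0\big)\|Z'\|^2.
\]
So $\|Z'\|^2\le4\|Z_{\lambda'}\|^2\lesssim Q_RM_R$, by \eqref{energy}. By (F3), the part of $Z_0*Z_0(k_x)$ coming from $t>3R$ is exponentially small in $R$. The remaining part is at most $e^3\|Z'\|^2$. Hence the range $\lambda\le1/(LQ_R)$ contributes $\lesssim M_R/L$.

\emph{Intermediate $\lambda$.} Here $\sigma_\lambda\le2L^2/R$ and $\int\lambda^{-2}\d\lambda\le LQ_R$, and
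\[
Z_\lambda*Z_\lambda(k_x)=\lambda^{-2}\int\widehat\rho_\lambda(\theta)^2e^{-i\theta x}\,\mathsf c(\d\theta).
\]
By \eqref{energy}, this range contributes $\lesssim L^3M_R$. Let $\zeta\in(0,1)$ and $x\in[R,(1+\zeta)R]$. Splitting at $|\theta|=K\sigma_\lambda$ and using \eqref{smooth}, we see that its contributions to $I(x)$ and to $I(R)$ differ by $\lesssim L^3(\eps+KL^2\zeta)M_R$.

The choice $L=L_0$ shows that $I(x)\lesssim M_R$. By \eqref{vI}, $|v(x)-I(x)|\lesssim\eps M_R$. The choice $L=\eps^{-1/6}$ then gives, for large $R$,
\begin{equation}\label{osc}
\sup_{R\le x\le(1+\zeta)R}|v(x)-v(R)|\lesssim(\eps^\eta+K\eps^{-1}\zeta)M_R.
\end{equation}

On the other hand, $Z_0[0,R]\sim Q_R/\Gamma(1+\beta)$ by Karamata's Tauberian theorem. Using (F3) near the endpoints of the interval,
\begin{align*}
\frac1{\zeta R}\int_R^{(1+\zeta)R}v(x)\,\d x&=\frac{2Z_0[R,(1+\zeta)R]+O(1)}{\Theta\zeta R}\\
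&=2M_R\Big(\frac{(1+\zeta)^\beta-1}{\zeta\,\Gamma(1+\beta)}+o(1)\Big).
\end{align*}
Combine this with \eqref{osc}, let $R\to\infty$, and then let $\zeta\downarrow0$. We obtain
\[
\limsup_{R\to\infty}\Big|\frac{v(R)}{2M_R}-\frac1{\Gamma(\beta)}\Big|\lesssim\eps^\eta.
\]
The implied constant depends only on $\beta$, so a small enough $\eps$ proves the proposition. \hfill$\Box$

\end{document}
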